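\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Cb}{\boldsymbol{C}}
\newcommand{\tp}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\dt}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\End}{\mathrm{End}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\nch}{\overline{\mathrm{ch}}}
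\newcommand{\rk}{\mathrm{rk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}
\title{On simple quotients of the enveloping algebra of $\fsl(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\chi$ be a central character of the enveloping algebra of the complex Lie algebra $\fsl(n)$, and let $S_\chi$ be the unique simple quotient with this character. We prove that an infinite dimensional $S_\chi$, regarded as an abstract $\C$-algebra, determines $n$ and determines $\chi$ up to the diagram automorphism. There is no restriction on the character or on the Goldie rank. This solves the isomorphism problem for simple quotients of $U(\fsl(n))$, which was solved by Dixmier for $n=2$. The same data are recovered from every primitive quotient that has no finite dimensional representations.
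\end{abstract}

\section{Introduction}
Let $\g$ be the complex Lie algebra $\fsl(n)$, $n\geqslant 2$, and let $U$ be its enveloping algebra. Over every character $\chi$ of the center of $U$ there lies a unique maximal ideal $I_\chi$, and the algebras $S_\chi=U/I_\chi$ exhaust the simple quotients of $U$. The automorphism $\vartheta\colon x\mapsto -x^{T}$ of $\g$ takes $\chi$ to a character that we denote by $-\chi$, so $S_\chi\simeq S_{-\chi}$. The isomorphism problem asks for all coincidences among the $S_\chi$. The finite dimensional ones are matrix algebras, whose sizes are given by the Weyl formula. We prove that the others admit no further coincidences: {\em two infinite dimensional algebras $S_\chi$ and $S_{\chi'}$ are isomorphic if and only if $\chi'=\pm\chi$}. The isomorphism is not assumed to respect the filtration or the action of $\g$. Theorem \ref{main} also compares different values of $n$ and matrix algebras over the $S_\chi$.

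For $n=2$ the primitive quotients were classified up to isomorphism by Dixmier, \cite{D}, and up to Morita equivalence by Hodges, \cite{H}. In higher rank, Hodges, Holland, Perets and Polo computed Hattori--Stallings traces of minimal primitive quotients as a step towards a classification, see \cite{P} and the references there. Tikaradze, \cite{T}, showed how to recover the Lie algebra from the center of a reduction modulo a large prime, following the approach of \cite{BK} to the Weyl algebra. We use his argument to recover $n$ and the associated nilpotent orbit. It does not separate the infinitely many simple quotients attached to one orbit. To our knowledge, their classification was open for all $n\geqslant 3$.

For $n\geqslant 3$ the infinite dimensional $S_\chi$ need not be domains. They are algebras of twisted differential operators on homogeneous vector bundles, generally of high rank, over partial flag varieties. The main task is to recover the bundle. Its rank and the Morita class of the algebra do not suffice. For example, in the notation of Section \ref{prelim}, the characters $\{0,0,2,2,5,5\}$ and $\{0,0,1,1,6,6\}$ give two bundles of rank $225$ on the Grassmannian $Gr(3,6)$. The two algebras are Morita equivalent by the translation principle, and by our theorem they are not isomorphic.

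We rely on the discovery of Bezrukavnikov, Mirkovi\'c and Rumynin, \cite{BMR}, that differential operators in characteristic $p$ form an Azumaya algebra, which splits near a Springer fiber. The reduction of $S_\chi$ does not determine the splitting bundle. Indeed, $S_\chi$ has several realizations on the same flag variety, related by permutations of the highest weight, and they give different bundles. We show by counting that these realizations account for the whole ambiguity.

Sections \ref{prelim} and \ref{diff} fix the notation and construct the realizations. In Section \ref{chern} we recover a homogeneous bundle from its Chern character. Section \ref{surf} deals with rigid bundles on the resolution of a Kleinian singularity of type $A$. These two ingredients give the lower and upper bounds for the count in Section \ref{split}. The classification is completed in Section \ref{iso}.

\section{Preliminaries}\label{prelim}
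Put $G=SL(n)$. Weights are $n$-tuples modulo multiples of $(1,\ldots,1)$, and $\rho=(n-1,\ldots,1,0)$. We identify the central character of highest weight $\la$ with the multiset of entries of $\la+\rho$, taken up to a common translation. From now on we normalize it to have zero sum.

For a coset $\Omega\in\C/\Z$ and an integer $j\geqslant 1$, consider the set of elements of $\Omega$ that occur in $\chi$ at least $j$ times. The non-empty sets obtained in this way, counted with repetitions, are called the {\em columns} of $\chi$. Let $n_1\geqslant\ldots\geqslant n_r$ be their sizes, and put $d=\sum_{i<j}n_in_j$. An {\em arrangement} of $\chi$ is a sequence $\Cb=(C_1,\ldots,C_r)$ listing the columns so that $|C_i|=n_i$. Exchanging two equal columns does not change the arrangement.

By a Harish-Chandra bimodule we mean a finitely generated $U$-bimodule whose adjoint $\g$-action integrates to $PGL(n)$. Those with a central character have finite length, and the annihilators of the simple ones are primitive. We need the following consequences of the classification theorems of Joseph, \cite{Jo}, and Bernstein--Gelfand, \cite{BG}; see also \cite{Ja}, Chapters 5--7 and 10.

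\begin{propn}\label{known}
{\rm (i)} The Gelfand--Kirillov dimension of $S_\chi$ is $2d$. It is greater than $2d$ for all other primitive quotients with central character $\chi$.

{\rm (ii)} A simple Harish-Chandra bimodule with both annihilators equal to $I_\chi$ is isomorphic to $S_\chi$.
\end{propn}
\begin{proof}
Take a dominant weight $\la$ with character $\chi$. Its integral Weyl group $W_\la$ is a product of symmetric groups. Let $W^0$ be the stabilizer of $\la+\rho$ and $v$ its longest element. The primitive ideals over $\chi$ are the annihilators $I(w)$ of the simple modules of highest weight $w(\la+\rho)-\rho$, where $w\in W_\la$ is longest in $wW^0$. Two of them coincide exactly when the elements $w$ are in the same left cell, and $I_\chi=I(v)$.

The dimension of $U/I(w)$ is $n^2$ minus the sum of squares of the column lengths in the Robinson--Schensted tableaux of $w(\la+\rho)$, one tableau for each coset $\Omega$. For $w=v$ these are the columns of $\chi$, which gives $2d$. The dimension drops under a proper inclusion of prime ideals, whence (i).

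Simple bimodules with both central characters $\chi$ are indexed by the longest elements $w$ of the double cosets in $W^0\backslash W_\la/W^0$. Their annihilators are $I(w)$ and $I(w^{-1})$. If both are $I_\chi$, then $w$ has the same pair of Robinson--Schensted tableaux as the involution $v$. Hence $w=v$, and there is only one such bimodule.
\end{proof}

In particular, $S_\chi$ is finite dimensional only for $r=1$. We assume $r\geqslant 2$ until Corollary \ref{prim}.

Let $X$ be the variety of flags $F_0\supset F_1\supset\ldots\supset F_r=0$ in the natural representation $F_0$, with $\dim F_{i-1}/F_i=n_i$. It has dimension $d$. Denote by $\Qc_i$ the bundle with fiber $F_{i-1}/F_i$, and put $\xi_i=c_1(\Qc_i)$. The bundles $\det\Qc_i$ generate $\Pic(X)$. The rational Chow ring of $X$ is generated by the Chern classes of the $\Qc_i$, subject to the relation $\prod_ic(\Qc_i)=1$.

The cotangent bundle $Y=T^*X$ consists of the pairs $(F,e)$ with $e\in\g$ and $eF_{i-1}\subset F_i$. The projection to $e$ is a projective Poisson morphism $\pi\colon Y\to N$. Here $N\subset\g\simeq\g^*$ is the closure of the nilpotent orbit $O$ whose Jordan type is transposed to $(n_1,\ldots,n_r)$. The fiber $\pi^{-1}(0)$ is the zero section $X$.

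By a {\em run} we mean a maximal interval $J=\{a+1,\ldots,a+l\}$ with $l\geqslant2$ on which $n_i$ has a constant value $m$. The following facts are standard, \cite{KP1,KP2}.
\begin{itemize}
\item[(a)] The variety $N$ is normal, $\pi$ is an isomorphism over $O$, and $H^i(Y,\Oc_Y)=0$ for $i>0$. The preimage of an orbit of codimension $2c$ has codimension at least $c$.
\item[(b)] The orbits $O_J$ of codimension two correspond to the runs. The transposed Jordan type of $O_J$ results from replacing $(m^l)$ with $(m+1,m^{l-2},m-1)$. \'Etale locally along $O_J$, the map $\pi$ is the product of a smooth variety and the minimal resolution of the surface $xy=z^l$.
\end{itemize}
These varieties and maps are defined over $\Z$. For fixed $n$, statements (a) and (b) therefore hold also over algebraically closed fields of sufficiently large characteristic.

\begin{lemma}\label{chain}
The fiber of $\pi$ over $e\in O_J$ is a chain of lines $Z_j$, $a<j<a+l$, with $\xi_i\cdot Z_j=\dt_{ij}-\dt_{i,j+1}$.
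\end{lemma}
\begin{proof}
Put $F_i=e^iF_0$ for $i\leqslant a$ and for $i\geqslant a+l$. The operator $e$ has Jordan type $(l^{m-1},l-1,1)$ on $F_a/F_{a+l}$. Split this space as $V'\oplus V''$, of types $(l^{m-1})$ and $(l-1,1)$. The flag $(e^iV')$ together with any complete $e$-stable flag in $V''$ gives a point of the fiber. Such flags in $V''$ form the subregular Springer fiber, which is a chain of $l-1$ lines. Along its component $Z_j$ only $F_j$ varies, and this gives the degrees. By (b), the fiber has no other components.
\end{proof}

\section{Realizations of $S_\chi$ by differential operators}\label{diff}
Let $\Cb=(C_1,\ldots,C_r)$ be any sequence of sets with $|C_i|=n_i$, each contained in a coset of $\Z$. Define a weight $\la$ by listing the sets one after another as the entries of $\la+\rho$, each in decreasing order. The $i$-th block of $\la$ is $\kappa_i+(\theta_i,\ldots,\theta_i)$, where $\kappa_i$ is a partition with last part zero and $\theta_i\in \C$. Using Schur functors, put
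$$
E_{\Cb}=E\tp\bigotimes_i(\det\Qc_i)^{\theta_i},\qquad E=\bigotimes_i\Sigma^{\kappa_i}\Qc_i.
$$
For sets of integers this is a homogeneous vector bundle. In general it is a twisted bundle, and its sheaf $\Dc_{\Cb}$ of differential operators is defined as usual. The order filtration has $\mathrm{gr}\,\Dc_{\Cb}=\cEnd(E)\tp S(T_X)$. The $G$-action gives a homomorphism $U\to H^0(X,\Dc_{\Cb})$ with the central character of $\la$.

The next proposition is a variant of the results on scalar induction in \cite{BJ,BB}.

\begin{propn}\label{real}
For every arrangement $\Cb$ of $\chi$, the map $U\to H^0(X,\Dc_{\Cb})$ is onto with kernel $I_\chi$, and $H^i(X,\Dc_{\Cb})=0$ for $i>0$.
\end{propn}
\begin{proof}
Since $\pi$ is proper, the cohomology of $\mathrm{gr}\,\Dc_{\Cb}$ is a finitely generated $\C[N]$-module. Hence each $H^i=H^i(X,\Dc_{\Cb})$ is a finitely generated left $U$-module, and the image of $U$ in $H^0$ has Gelfand--Kirillov dimension at most $2d$. Each $H^i$ is a Harish-Chandra bimodule over this image. By Proposition \ref{known}, all its composition factors are isomorphic to $S_\chi$. Their number is $\dim (H^i)^G$, because $S_\chi^G=\C$.

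Let $L$ be a Levi factor of the stabilizer of a point of $X$, let $\fu$ be the nilradical of the Lie algebra of that stabilizer, and let $E_0$ be the fiber of $E$. By \cite{Bo}, the space $H^\bullet(X,\cEnd(E)\tp S^jT_X)^G$ is computed by a complex with terms
$$
\bigl(\Lambda^i\fu^*\tp S^j\fu^*\tp\End(E_0)\bigr)^L .
$$
A central cocharacter of $L$ acts on $\fu^*$ with positive weights and on $\End(E_0)$ trivially. So these terms vanish unless $i=j=0$, and the remaining term is $\C$ by the Schur lemma. Thus $H^0$ has length one and the other $H^i$ vanish.
\end{proof}

Let $R\subset\C$ be a finitely generated subring containing $1/n!$ and the entries of $\chi$. The sheaves $\Dc_{\Cb}$ are defined over $R$, where we use differential operators without divided powers. They are $R$-flat and compatible with base change. Let $A_R$ be the image of $U(\g_R)$ in $S_\chi$, and put $A_B=A_R\tp_RB$ for a commutative $R$-algebra $B$. Note that $A_B$ does not depend on an arrangement.

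\begin{corollary}\label{spread}
After inverting a non-zero element of $R$, the algebra $A_R$ is $R$-flat, and for all $B$ and all arrangements $\Cb$ one has
$$
H^0(X_B,\Dc_{\Cb,B})=A_B,\qquad H^i(X_B,\Dc_{\Cb,B})=0,\quad i>0.
$$
\end{corollary}
\begin{proof}
As above, the $H^i(X_R,\Dc_{\Cb,R})$ are finitely generated over $U(\g_R)$. The module $H^0$ has no $R$-torsion, so it embeds in $S_\chi$ and contains $A_R$. The modules $H^0/A_R$ and $H^i$, $i>0$, vanish after tensoring with $\C$. Hence one non-zero element of $R$ kills all of them. Once it is inverted, the \v Cech complex of a finite affine cover is a finite right resolution of $A_R$ by flat $R$-modules. Therefore $A_R$ is flat, and the resolution stays exact under any base change.
\end{proof}

\section{Chern characters of homogeneous bundles}\label{chern}
In this section $\Cb$ and $\Cb'$ are sequences of sets of integers, of sizes $n_1,\ldots,n_r$. We write $\nch=\ch/\rk$ for the normalized Chern character. As usual, $s_\kappa$, $e_j$ and $h_j$ are the Schur, elementary and complete symmetric polynomials. Put
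$$
m^{\overline{j}}=m(m+1)\cdots(m+j-1),\qquad m^{\underline{j}}=m(m-1)\cdots(m-j+1).
$$

\begin{propn}\label{character}
If $\nch(E_{\Cb})=\nch(E_{\Cb'})$, then there is an integer $c$ such that $C_i=C_i'+c$ for all $i$.
\end{propn}
\begin{proof}
For $C=\{c_1,\ldots,c_m\}$ and $x=(x_1,\ldots,x_m)$, let $B_C(x)$ be the power series with constant term $1$ proportional to $\det(\exp(c_ax_b))/\prod_{a<b}(x_a-x_b)$. The Cauchy--Binet formula gives
\begin{equation}\label{CB}
B_C(x)=\sum_\kappa s_\kappa(C)s_\kappa(x)\prod_{a=1}^m\frac{(m-a)!}{(\kappa_a+m-a)!}.
\end{equation}
Let $x^{(i)}$ be the Chern roots of $\Qc_i$. By the Weyl character formula, $\nch(E_{\Cb})$ is the product of $\prod_iB_{C_i}(x^{(i)})$ and an invertible class independent of $\Cb$. So the class $\prod_iB_{C_i}(x^{(i)})$ is the same for $\Cb$ and $\Cb'$.

For $i\neq i'$, define a homomorphism from the Chow ring to $\Q[z]/(z^{n_i+1})$ by
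$$
c(\Qc_i)\mapsto(1+z)^{-1},\qquad c(\Qc_{i'})\mapsto 1+z,
$$
sending the other total Chern classes to $1$. It kills $h_j(x^{(i)})$ and $e_j(x^{(i')})$ for $j\geqslant2$. By the Jacobi--Trudi identities, only one-column diagrams survive in (\ref{CB}) for $x^{(i)}$, and only one-row diagrams for $x^{(i')}$. Our class is thus sent to
\begin{equation}\label{product}
\Bigl(\sum_{j=0}^{n_i}\frac{e_j(C_i)(-z)^j}{n_i^{\underline j}}\Bigr)
\Bigl(\sum_{j\geqslant0}\frac{h_j(C_{i'})z^j}{n_{i'}^{\overline j}}\Bigr)\mod z^{n_i+1}.
\end{equation}
The linear term shows that the mean of $C_i$ minus the mean of $C'_i$ is a number $c$ independent of $i$. Translate all the $C'_i$ by $c$. This multiplies our class by $\exp(c\sum_i\xi_i)=1$, and it makes $h_1(C_i)=h_1(C'_i)$ for all $i$.

Let $j\geqslant2$, and suppose that all symmetric polynomials of degree less than $j$ agree on $C_i$ and $C_i'$, for every $i$. Put $\dt_i=h_j(C_i)-h_j(C_i')$. Then $e_j(C_i)-e_j(C'_i)=(-1)^{j-1}\dt_i$. In particular, $\dt_i=0$ if $n_i<j$. If $n_i\geqslant j$, the coefficient of $z^j$ in (\ref{product}) yields
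$$
\dt_i/n_i^{\underline j}=\dt_{i'}/n_{i'}^{\overline j}\qquad\mbox{for all } i'\neq i .
$$
Choose $i$ with the greatest value of $|\dt_i|/n_i^{\overline j}$. If $\dt_i\neq0$, then $n_i\geqslant j$ and $0<n_i^{\underline j}<n_i^{\overline j}$. Any $i'\neq i$ would then give a greater value, and such an $i'$ exists since $r\geqslant2$. Hence all $\dt_i$ vanish. By induction, the translated $C'_i$ coincide with the $C_i$. This also forces $c\in\Z$.
\end{proof}

Now let the ground field be $k=\overline{\mathbb F}_p$. Our varieties are defined over $\mathbb F_p$, so we identify them with their Frobenius twists and regard $\Fr\colon X\to X$ as a $k$-morphism. Write $\bar C_i$ for the mean of $C_i$, and $\bar\rho_i$ for the mean of the $i$-th block of $\rho$.

\begin{corollary}\label{frob}
{\rm (i)} One has $c_1(\Fr_*E_{\Cb})/\rk(\Fr_*E_{\Cb})=\sum_i(\bar C_i/p-\bar\rho_i)\xi_i$.

{\rm (ii)} Suppose that $p$ does not divide $n$, and that $p$ divides the sum of all entries of $\Cb$ and that of $\Cb'$. If $\nch(\Fr_*E_{\Cb})=\nch(\Fr_*E_{\Cb'}\tp L)$ for a line bundle $L$, then $C_i$ is a translate of $C_i'$ by a multiple of $p$, for every $i$.
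\end{corollary}
\begin{proof}
The Riemann--Roch theorem reads $\ch(\Fr_*E_{\Cb})\,\mathrm{td}(X)=\Fr_*\bigl(\ch(E_{\Cb})\,\mathrm{td}(X)\bigr)$. Here $\Fr_*$ multiplies classes of codimension $j$ by $p^{d-j}$, as one sees on Schubert varieties. Statement (i) follows, because $c_1(E_{\Cb})/\rk(E_{\Cb})=\sum_i(\bar C_i-\bar\rho_i)\xi_i$ and $c_1(T_X)=2\sum_i\bar\rho_i\xi_i$.

In (ii), write $L=\bigotimes_i(\det\Qc_i)^{m_i}$. The projection formula and Riemann--Roch give $\nch(E_{\Cb})=\nch(E_{\Cb'}\tp L^p)$. By Proposition \ref{character}, $C_i=C_i'+pm_i+c$. Summing the entries, we see that $p$ divides $nc$ and hence $c$.
\end{proof}

\section{Rigid bundles on a Kleinian resolution}\label{surf}
A vector bundle $\Fc$ is called {\em rigid} if $\Ext^1(\Fc,\Fc)=0$. Let $K$ be an algebraically closed field, and let $\Sigma$ be the minimal resolution of $\Spec K[\![x,y,z]\!]/(xy-z^l)$. Its closed fiber $Z$ is a reduced chain of lines $Z_1,\ldots,Z_{l-1}$. The ideal $\Ic$ of $Z$ is generated by global sections, and $H^2$ vanishes on coherent sheaves.

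The group $\Pic(\Sigma)$ is the weight lattice $\Lambda=\Z^l/\Z(1,\ldots,1)$, where $\Oc(\nu)$ has degree $\nu_j-\nu_{j+1}$ on $Z_j$. Divisors supported on $Z$ form the root lattice $\Lambda_0$, so $\Pic(\Sigma\setminus Z)=\Lambda/\Lambda_0$. Let $W$ be the symmetric group on $l$ letters and $W_{\rm aff}=W\ltimes\Lambda_0$. Recall that $W_{\rm aff}$ is transitive on alcoves and acts trivially on $\Lambda/\Lambda_0$. A closed alcove contains exactly one weight from each class in $\Lambda/\Lambda_0$.

\begin{lemma}\label{alcove}
A rigid bundle $\Fc$ on $\Sigma$ is a direct sum of line bundles. The multiset $M(\Fc)\subset\Lambda$ of their weights lies in a closed alcove. Every reflection in $W_{\rm aff}$ that fixes the barycenter of $M(\Fc)$ fixes all its elements.
\end{lemma}
\begin{proof}
A vector bundle on a chain of lines is a sum of line bundles, \cite{IU}. So there are a sum $\Fc_0$ of line bundles on $\Sigma$ and an isomorphism $\Fc_0|_Z\to\Fc|_Z$. The obstructions to extending it to the infinitesimal neighborhoods of $Z$ lie in $H^1(Z,\cEnd(\Fc)\tp\Ic^j/\Ic^{j+1})$. These groups vanish, because the sheaves are quotients of sums of copies of $\cEnd(\Fc)$. The theorem on formal functions now gives $\Fc\simeq\Fc_0$.

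Take $\nu,\nu'\in M(\Fc)$ and a root $\al=\ve_a-\ve_b$, $a<b$. The restriction of $\Oc(\nu-\nu')$ to $Z_a\cup\ldots\cup Z_{b-1}$ has no $H^1$. Its Euler characteristic $(\nu-\nu',\al)+1$ is therefore non-negative. Thus $\al$ takes either one value or two consecutive values on $M(\Fc)$. In the second case its value at the barycenter lies strictly between the two. Hence any closed alcove containing the barycenter contains $M(\Fc)$. For the same reason, if $\al$ is an integer at the barycenter, then it takes that value on all of $M(\Fc)$.
\end{proof}

\begin{lemma}\label{extend}
Let $\Fc$ and $\Fc'$ be rigid bundles on $\Sigma$, and let $f$ be an isomorphism between their restrictions to $\Sigma\setminus Z$. Then $M(\Fc')\in W_{\rm aff}M(\Fc)$. If $M(\Fc')=M(\Fc)$, then $f$ extends to an isomorphism over $\Sigma$.
\end{lemma}
\begin{proof}
Apply the Krull--Schmidt theorem to the modules of sections over $\Sigma\setminus Z$, which are finite over a complete local ring. It shows that the two multisets have the same image in $\Lambda/\Lambda_0$, with multiplicities. An element of $W_{\rm aff}$ that matches their alcoves therefore matches the multisets.

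Suppose that the multisets are equal. The matrix entries of $f$ and $f^{-1}$ are rational sections of bundles $\Oc(\eta)$, where $\eta$ is a difference of two elements of $M(\Fc)$. By Lemma \ref{alcove}, we can take all coordinates of $\eta$ in $\{0,1\}$. Assume that an entry has a non-zero polar divisor $D=\sum_jm_jZ_j$. It defines a section of $\Oc(\eta)(D)$ that does not vanish identically on any component of $D$. Hence $\eta\cdot D+D^2\geqslant0$. On the other hand, the integer vector $u=\sum_jm_j(\ve_j-\ve_{j+1})$ is non-zero and has zero sum, so
$$
\eta\cdot D=\sum_a\eta_au_a\leqslant\frac12\sum_a|u_a|<\sum_au_a^2=-D^2 .
$$
This is a contradiction, so both $f$ and $f^{-1}$ are regular.
\end{proof}

\section{Splitting bundles}\label{split}
Choose $R$ as in Corollary \ref{spread}, and invert in it all non-zero differences of entries of $\chi$. By a theorem of Cassels, \cite{C}, a finitely generated subring of $\C$ embeds in $\Z_p$ for infinitely many primes $p$. Fix such an embedding, with $p>\max(3,n^2)$ and so large that (a) and (b) hold over $k=\overline{\mathbb F}_p$. All varieties are now taken over $k$.

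For each column $C$ of $\chi$, choose a translate $\tilde C\subset\Z$ whose entries are congruent to the corresponding entries of $C$ modulo $p\Z_p$. Equal columns receive equal translates. The sum of all these integers is divisible by $p$. An arrangement $\Cb$ gives a sequence $\tilde\Cb$, and $\Dc_{\Cb,k}$ is the sheaf of crystalline differential operators on the vector bundle $E_{\tilde\Cb}$.

We use the following results of \cite{BMR}, Sections 1 and 2. The center of $\Dc_{\Cb,k}$ is the sheaf of functions on the Frobenius twist of $Y$, and $\Dc_{\Cb,k}$ is an Azumaya algebra on it. Its restriction to the zero section is $\cEnd(\Fr_*E_{\tilde\Cb})$. For $x\in\g_{\mathbb F_p}$, the element $x^p-x^{[p]}$ of the enveloping algebra is mapped to the pullback under $\pi$ of the linear function $x$. These statements pass from the trivial bundle to $E_{\tilde\Cb}$ by tensoring with $E_{\tilde\Cb}$ on the left and with its dual on the right.

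Since $A_{\Z_p}$ is flat, the center of $A_{\mathbb F_p}$ has the Poisson bracket $\{u,v\}=p^{-1}[\tilde u,\tilde v]\bmod p$, where $\tilde u,\tilde v$ are lifts. We extend it linearly to the center of $A_k$.

\begin{lemma}\label{center}
The center of $A_k$ is $k[N]$, with the negative of the Kirillov--Kostant bracket. This identification does not depend on the arrangement.
\end{lemma}
\begin{proof}
By Corollary \ref{spread} and (a), $A_k$ is a finite torsion free $k[N]$-algebra, which becomes central simple over $k(N)$. Its center is integral over $k[N]$ and lies in $k(N)$, so it is $k[N]$ by normality. The linear functions are the images of $x^p-x^{[p]}$ for every arrangement. Their brackets were computed in \cite{KR}; see also \cite{T}, Lemma 1.
\end{proof}

Let $\hat\Oc$ be the completion of $k[N]$ at the origin, and put $\hat Y=Y\times_N\Spec\hat\Oc$. This is a regular scheme, proper over $\hat\Oc$.

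\begin{lemma}\label{splitting}
Restriction identifies $\Pic(\hat Y)$ with $\Pic(X)$. For every arrangement $\Cb$ there is a rigid bundle $\Ec_{\Cb}$ on $\hat Y$ such that
$$
\Ec_{\Cb}|_X\simeq\Fr_*E_{\tilde\Cb},\qquad \End(\Ec_{\Cb})\simeq A_k\tp_{k[N]}\hat\Oc\quad\mbox{as $\hat\Oc$-algebras}.
$$
\end{lemma}
\begin{proof}
The sheaves of units on two consecutive infinitesimal neighborhoods of $X$ differ by $S^jT_X$, which has no higher cohomology by (a). So restriction from one neighborhood to the previous one is bijective on Picard groups and injective on Brauer groups. It follows that the splitting bundle $\Fr_*E_{\tilde\Cb}$ extends, step by step, to splitting bundles on all these neighborhoods. The Grothendieck existence theorem gives the statement on $\Pic(\hat Y)$, as well as a bundle $\Ec_{\Cb}$ with $\cEnd(\Ec_{\Cb})\simeq\Dc_{\Cb,k}|_{\hat Y}$. Its endomorphisms and its rigidity are given by Corollary \ref{spread} and flat base change.
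\end{proof}

\begin{propn}\label{count}
Let $t\geqslant 1$, and let $\Fc$ be a rigid bundle on $\hat Y$ with $\End(\Fc)\simeq\Mat_t(A_k\tp_{k[N]}\hat\Oc)$ as $\hat\Oc$-algebras. Then $\Fc\simeq\Ec_{\Cb}^{\oplus t}\tp L$ for an arrangement $\Cb$ of $\chi$ and a line bundle $L$.
\end{propn}
\begin{proof}
Consider all such $\Fc$ up to isomorphism and tensoring with line bundles. The bundles $\Ec_{\Cb}^{\oplus t}$ are among them, and they lie in different classes. Indeed, if $\Cb$ and $\Cb'$ give the same class, then $C_i\equiv C_i'$ modulo $p$ by Corollary \ref{frob}(ii). Distinct entries of $\chi$ remain distinct modulo $p$, so $\Cb=\Cb'$. It is therefore enough to show that the number of classes does not exceed the number of arrangements.

We first describe $\hat Y$ over the orbits of codimension two. Let $J$ be a run of length $l$. The closure of $O_J$ is an irreducible cone, so its ideal generates a prime ideal of height two in $\hat\Oc$. Complete the local ring at this prime and extend the residue field to its algebraic closure. By (b), this base change turns $\hat Y$ into a surface $\Sigma_J$ of the kind considered in Section \ref{surf}. The base change is flat, so it preserves rigidity.

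By Lemma \ref{chain}, the exceptional curves of $\Sigma_J$ are distinguished by their degrees with respect to the $\xi_i$. Hence they are not permuted by automorphisms of the residue field extension, and each of them is the pullback of a prime divisor on $\hat Y$. Let $V\subset\hat Y$ be the preimage of $O$. By (a), the divisors just described, for all $J$, are the only prime divisors in $\hat Y\setminus V$.

Now fix an arrangement $\Cb$ and put $\Ec=\Ec_{\Cb}^{\oplus t}$. Since $\pi$ is an isomorphism over $O$, the hypothesis on $\Fc$ gives an isomorphism of algebras $\cEnd(\Fc)|_V\simeq\cEnd(\Ec)|_V$. So $\Fc|_V$ and $\Ec|_V$ differ by a line bundle, which extends to the regular scheme $\hat Y$. In each class we can thus choose a bundle $\Fc$ together with an isomorphism $\Fc|_V\simeq\Ec|_V$. Put $M_J(\Fc)=M(\Fc|_{\Sigma_J})$. By Lemma \ref{extend}, we obtain for every run an element
\begin{equation}\label{invariant}
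[M_J(\Fc)]\in\Lambda_0\backslash W_{\rm aff}M_J(\Ec).
\end{equation}

These elements separate the classes. Suppose that they agree for $\Fc$ and $\Fc'$. Twist $\Fc'$ by a divisor supported outside $V$ so that $M_J(\Fc')=M_J(\Fc)$ for all $J$. By Lemma \ref{extend}, the isomorphism $\Fc|_V\simeq\Fc'|_V$ and its inverse then have no poles along any prime divisor. Hence they extend to $\hat Y$.

It remains to bound the size of the set in (\ref{invariant}). By Lemma \ref{splitting}, $\det\Ec$ is pulled back from $X$. Lemma \ref{chain} and Corollary \ref{frob}(i) show that the barycenter of $M_J(\Ec)$ has coordinates
$$
\mu_i=\frac{1}{p\,n_i}\sum_{c\in\tilde C_i}c-\bar\rho_i,\qquad i\in J .
$$
For $i,i'\in J$ the difference $\bar\rho_i-\bar\rho_{i'}=n_i(i'-i)$ is an integer. So $C_i=C_{i'}$ implies $\mu_i-\mu_{i'}\in\Z$. In that case the transposition $(i,i')$ lifts to a reflection in $W_{\rm aff}$ fixing the barycenter. By Lemma \ref{alcove}, this reflection fixes $M_J(\Ec)$. Such transpositions generate the stabilizer $W_J\subset W$ of the sequence $(C_i)_{i\in J}$. Therefore the set in (\ref{invariant}) has at most $l!/|W_J|$ elements. The product of these numbers over all runs is the number of arrangements.
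\end{proof}

\section{Classification of the algebras $S_\chi$}\label{iso}
An isomorphism of algebras may act non-linearly on the center of the reduction. The following lemma removes this difficulty.

\begin{lemma}\label{lift}
Let $\phi$ be a Poisson automorphism of $N$ that fixes the origin and has identity differential there. Then $\phi$ lifts to an automorphism of $Y$ that preserves $X$ and acts trivially on its Chow ring.
\end{lemma}
\begin{proof}
The maps $\phi_s(e)=s^{-1}\phi(se)$, $s\neq0$, are Poisson automorphisms. They and their inverses extend regularly to $s=0$, with $\phi_0=\mathrm{id}$. So they define an automorphism $\tilde\phi$ of $N\times\A^1$ over $\A^1$. Let $\psi$ be the induced birational transformation of $Y\times\A^1$. Since $\pi$ is proper, $\psi$ is defined outside a subset of codimension two.

Let $\omega$ be the symplectic form of $Y$. As the $\phi_s$ are Poisson, $\psi$ preserves the nowhere vanishing form $\omega^d\wedge ds$. Thus $\psi$ is \'etale on its domain and, being birational, is an open embedding there. The same holds for $\psi^{-1}$. Consequently $\psi$ is an isomorphism in codimension one.

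Take an ample line bundle $L$ on $Y$. Since $\Pic(Y\times\A^1)=\Pic(Y)$, the transform of $L\boxtimes\Oc$ under $\psi$ is $L'\boxtimes\Oc$ for some $L'$. Put
$$
B=\bigoplus_{j\geqslant0}H^0(Y,L^j),\qquad B'=\bigoplus_{j\geqslant0}H^0(Y,L'^j).
$$
Sections extend across subsets of codimension two, so $\psi$ gives a graded $k[s]$-isomorphism $B[s]\to B'[s]$, equal to $\tilde\phi^*$ in degree zero. At $s=0$ it gives a $k[N]$-linear isomorphism $B\to B'$. Using the latter to identify $B'$ with $B$, we get a graded automorphism of $B[s]$ that extends $\tilde\phi^*$ and is the identity at $s=0$.

As $\mathrm{Proj}\,B=Y$, this is a family of automorphisms $\psi_s$ of $Y$ over $\phi_s$, with $\psi_0=\mathrm{id}$. They preserve $X=\pi^{-1}(0)$. By homotopy invariance, $\psi_1$ acts trivially on the Chow ring of $X$.
\end{proof}

\begin{thm}\label{main}
Let $\chi$ and $\chi'$ be central characters of $\fsl(n)$ and $\fsl(n')$, and suppose that $S_\chi$ is infinite dimensional. For $t,t'\geqslant1$, the $\C$-algebras $\Mat_t(S_\chi)$ and $\Mat_{t'}(S_{\chi'})$ are isomorphic if and only if $n=n'$, $t=t'$, and $\chi'=\pm\chi$.
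\end{thm}
\begin{proof}
The conditions are sufficient because of the automorphism $\vartheta$. Conversely, let $\Phi$ be an isomorphism. Then $S_{\chi'}$ is infinite dimensional too. We mark the objects related to $\chi'$ with a prime, and we put $f_\chi(z)=\prod_{c\in\chi}(z-c)$, with multiplicities.

Choose one ring $R$ that meets the requirements of Section \ref{split} for $\chi$, $\chi'$ and $-\chi'$. The algebras are finitely generated, so we can enlarge $R$ until $\Phi$ restricts to an isomorphism $\Mat_t(A_R)\to\Mat_{t'}(A'_R)$. We also invert all non-zero coefficients of $f_\chi-f_{\chi'}$ and $f_\chi-f_{-\chi'}$. Then we embed $R$ in $\Z_p$, with $p$ large enough for both $n$ and $n'$.

The reduction $\Phi_k$ is defined over $\Z_p$, so it respects the brackets on the centers. By Lemma \ref{center}, it induces a Poisson isomorphism $k[N]\to k[N']$. We now argue as in \cite{T}. The origin is the only point where the Poisson tensor vanishes, because $\g_k$ is perfect. The cotangent Lie algebra at the origin is $\g_k$, because $N\neq\{0\}$ spans the irreducible coadjoint module. So $\Phi_k$ induces an isomorphism $\g_k\to\g'_k$, and $n=n'$.

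Every automorphism of $\g_k$ is a conjugation, possibly composed with $\vartheta$, \cite{St}. Replacing $\chi'$ by $-\chi'$ and $\Phi$ by $\vartheta\Phi$ if necessary, we may assume that ours is a conjugation. Compose $\Phi_k$ with the action of a suitable element of $G(k)$ on $A'_k$ to make it the identity. The resulting isomorphism of centers is still Poisson. Since $N$ and $N'$ coincide with their tangent cones, we get $N=N'$. Hence $\chi$ and $\chi'$ have the same column sizes, so $X=X'$ and $Y=Y'$. On the center, $\Phi_k$ is now $\phi^*$ for an automorphism $\phi$ as in Lemma \ref{lift}. Let $\psi$ be its lift to $Y$, which also acts on $\hat Y$.

Take an arrangement $\Cb'$ of $\chi'$ and put $\Fc=(\psi^{-1})^*(\Ec'_{\Cb'})^{\oplus t'}$. This bundle is rigid. The completion of $\Phi_k$, followed by pullback under $\psi^{-1}$, is an $\hat\Oc$-linear isomorphism
$$
\Mat_t(A_k\tp_{k[N]}\hat\Oc)\to\End(\Fc).
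$$
By Proposition \ref{count}, $\Fc\simeq\Ec_{\Cb}^{\oplus t}\tp L$ for an arrangement $\Cb$ of $\chi$. Restrict this isomorphism to $X$, where $\psi$ does not change Chern characters. We obtain
$$
\nch(\Fr_*E_{\tilde\Cb'})=\nch(\Fr_*E_{\tilde\Cb}\tp L).
$$
Corollary \ref{frob}(ii) gives $f_\chi\equiv f_{\chi'}$ modulo $p$. The non-zero coefficients of $f_\chi-f_{\chi'}$ are units in $\Z_p$, so there are none. Thus $\chi=\chi'$. Finally, comparing Goldie ranks gives $t=t'$.
\end{proof}

\begin{corollary}\label{prim}
Let $I\subset U(\fsl(n))$ be a primitive ideal with central character $\chi$.

{\rm (i)} Suppose that $U/I$ has no non-zero finite dimensional modules. If it is isomorphic to a primitive quotient of $U(\fsl(n'))$ with central character $\chi'$, then $n=n'$ and $\chi'=\pm\chi$.

{\rm (ii)} In all cases, only finitely many primitive ideals $I'\subset U$ satisfy $U/I'\simeq U/I$.
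\end{corollary}
\begin{proof}
The algebra $U/I$ has a unique maximal ideal, with quotient $S_\chi$. So an isomorphism of primitive quotients induces an isomorphism $S_\chi\simeq S_{\chi'}$. In (i) these algebras are infinite dimensional, and Theorem \ref{main} applies. If they are finite dimensional, then $\chi'$ is the character of an irreducible module of a prescribed dimension. For fixed $n$, the Weyl formula leaves finitely many such characters. Statement (ii) follows, since there are finitely many primitive ideals over each central character.
\end{proof}

The classification obtained here is complete for simple quotients. For a non-maximal primitive ideal, we do not prove that the quotient determines the ideal itself up to $\vartheta$.

\end{document}
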